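# Stable minimal surfaces in four-manifolds below density three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stable minimal surfaces of codimension two satisfy no curvature estimate and no local genus bound. We study varifold limits of oriented stable minimal surfaces in an arbitrary Riemannian four-manifold. Wherever its density is less than three, such a limit is a branched minimal surface. If the manifold is closed and the density is less than three everywhere, then the genus of the surfaces stays bounded. Higher densities are left open.

## 1 Introduction

In 1983, Schoen [Sch] bounded the curvature of two-sided stable minimal surfaces in three-manifolds. It follows that, in a closed three-manifold, the area of such a surface bounds its genus and limits of such surfaces are smooth. This paper concerns the next dimension:

> Does the area of a stable minimal surface in a closed four-manifold bound its genus, and are limits of such surfaces branched minimal surfaces?

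De Lellis [DL] singles out the compactness problem as open even in $\mathbf R^4$.

In dimension three, stability can be weakened to a bound on the index [Sha, CKM, So, Ca]. It cannot be dropped: Chu and Stern [CS] construct doublings of unbounded genus. In dimension four there is a new difficulty.

**Example 1.1.** The curves $\zeta^2=\varepsilon\prod_{j=1}^N(z-z_j)$ minimize area in $\mathbf C^2$, and they converge to a double plane as $\varepsilon\to0$. Hence area bounds neither curvature nor genus locally, even at density two.

A genus bound must therefore be global. The basic rigidity result is the following.

**Theorem 1.2** (Micallef [Mi]; Edelen, Franco Reyna and Minter [EFM]). *The image of a connected, oriented, proper, stable minimal immersion into $\mathbf R^4$ with quadratic area growth is an algebraic curve for some orthogonal complex structure. Its degree is its density at infinity.*

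Holomorphicity has recently been proved assuming only completeness [HS4]. These results concern entire surfaces, and they say nothing about two sheets that collapse onto each other. Our main result treats this situation.

**Theorem 1.3.** *Let $(M,g)$ be a Riemannian four-manifold. Let $\Sigma_k$ be properly immersed, oriented, stable minimal surfaces converging as varifolds to $V$.*

1. *Near every point of density less than three, $V$ is a finite sum of branched minimal discs.*
2. *If $M$ is closed and $V$ has density less than three everywhere, then the total curvature and the genus of $\Sigma_k$ are bounded independently of $k$.*

**Corollary 1.4.** *Closed oriented stable minimal surfaces that converge with multiplicity two to an embedded surface in a closed four-manifold have bounded genus.*

**Remark 1.5.** This is a partial answer to the question. It settles the first case beyond Allard's theorem, with no assumption on the metric. I do not treat densities three and higher, or bounded index in place of stability.

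**Remark 1.6.** For area-minimizing currents, (1) is Chang's theorem [Ch, DSS]. For stationary varifolds near a double plane, [BMW] proves regularity under a topological hypothesis, and [HSp] treats two-valued Lipschitz graphs. The singular set of a stationary integral varifold in Euclidean space has codimension at least one [OAI]. These results do not give isolated singularities for limits of stable surfaces, and they do not control the topology of the $\Sigma_k$.

The proof rescales the distance between the two sheets and obtains a two-valued Jacobi field. Stability prevents topology from gathering along the nodal lines of this field, and its vanishing order bounds the topology elsewhere.

Several tools are borrowed. The frequency function and the subtraction of an average are Almgren's [Al], and the smoothed frequency is taken from [DS]. Ghiraldin and Spolaor [GS] count singular points of Dirichlet minimizers by induction on the frequency. The test field in Proposition 4.4 is a linear version of Micallef's. The global normalization over a multiply covered limit in Section 7 is the device used for pseudo-holomorphic curves in [DW].

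**Convention 1.7.** Balls in charts are Euclidean, and $A$ denotes the second fundamental form. We pass to subsequences without comment. For sequences, $s_k\ll t_k$ means $s_k/t_k\to0$.

## 2 Necks

**Definition 2.1.** A surface $\Sigma$ is **$\delta$-admissible** if it is a properly immersed, oriented, stable minimal surface in $(B_{1/\delta},g)$, where $\|g-g_{\rm eucl}\|_{C^{10}}\le\delta$, and its area in every ball of radius $r$ is at most $(2+\delta)\pi r^2$. A sequence is **admissible** if its members are $\delta_k$-admissible with $\delta_k\to0$. For bounded $x_k$ and $r_k\le1$, its **limit at $(x_k,r_k)$** is the varifold limit of the admissible sequence $(\Sigma_k-x_k)/r_k$.

By monotonicity, the surfaces of Theorem 1.3 become $\delta$-admissible after rescaling around a point of density at most two.

A **conic** is a smooth curve $\zeta^2=\vartheta^2z^2+\lambda z+\mu$ of degree two, in unitary affine coordinates for some orthogonal complex structure. It is a hyperbola if $\vartheta\neq0$ and a parabola otherwise. In $B_R$, a parabola lies within $O(\sqrt R)$ of a plane, and no conic lies within $o(\sqrt R)$ of a plane.

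**Lemma 2.2.** *Let $W$ be the limit of an admissible sequence. The curvatures are bounded near every point at which $W$ has density less than two. Moreover, one of the following holds:*

1. *The convergence is smooth, and $W$ is a conic or a union of at most two disjoint planes.*
2. *$W$ is a cone of density two. It consists of two transverse planes, or of four half-planes with a common edge, counted with multiplicity.*

*Proof.* If the curvature blew up near a point of density less than two, rescaling at almost maximal curvature would give a non-flat stable surface of density less than two at infinity. This contradicts Theorem 1.2. The same theorem gives (1) when all densities are less than two.

Otherwise $W$ is a cone, by monotonicity. Its link is either smooth or has a point of density two. In the second case $W$ is invariant along a line. ∎

We call a cone **flat** if it is a double plane.

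**Definition 2.3.** A point $x\in\Sigma$ is a **neck** if $\rho_x:=|A|(x)^{-1}\le1$ and $|A|\le2/\rho_x$ on $B_{\rho_x}(x)$.

**Lemma 2.4.**

1. *We have $|A|(y)\le\max\{1,\,2/\operatorname{dist}(y,\text{necks})\}$.*
2. *If $x_k$ are necks of an admissible sequence, then the limit at $(x_k,\rho_{x_k})$ is a conic. These conics form a compact family.*
3. *If $\rho_{x_k}\ll r_k\le1$, then the limit at $(x_k,r_k)$ is a cone with vertex $0$.*

*Proof.* If $|A|(y)\ge1$ and $y$ is not a neck, move by at most $1/|A|(y)$ to a point of twice the curvature, and repeat. This proves (1).

The limit in (2) contains a curved piece, so it is a conic by Lemma 2.2. The same argument applied to the conics themselves gives compactness. Conics have density two at infinity, so (3) follows from monotonicity. ∎

**Definition 2.5.** A **sheet** in $B_r(x)$ is an entire graph over a plane, with Lipschitz constant at most $1/10$, which is minimal inside $B_r(x)$. The **width** is
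$$w(x,r):=\inf_{\text{sheets }G}\ \sup_{y\in\Sigma\cap B_r(x)}\operatorname{dist}(y,G).$$

The width is monotone under inclusion of balls. By Lemma 2.4 (2), there is an $R_0$ such that $w(x,R_0\rho_x)\ge\rho_x/R_0$ at every neck.

Suppose the limit at $(x_k,r_k)$ is a cone with vertex $0$. If it is flat, then $w(x_k,Rr_k)/r_k\to0$. If it is not, then this ratio is asymptotically comparable to $R$.

## 3 The centre of a thin surface

In this section we find a minimal surface that approximates the average of two nearby sheets to better than first order. Fix small $\varepsilon,\delta>0$, and let $\Sigma$ be $\delta$-admissible.

Let $G$ be a minimal graph in $B_1$ of $C^5$-norm at most $\varepsilon$. Use Fermi coordinates $(z,u)$, with $z\in G$ and $u$ normal to $G$. We say that $\Sigma$ is **$a$-thin over $G$** if $|u|\le a\le\varepsilon$ on $\Sigma\cap B_1$ and $\operatorname{area}(\Sigma\cap B_{1/2})\ge3\pi/8$.

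Let $\nabla u$ be the covariant derivative along $\Sigma$. Let $L=\Delta+\mathcal R$ be the Jacobi operator of $G$, and let $X$ be a vector field on $G$, lifted horizontally. Put $e=|u|+|\nabla u|$. Since $G$ is minimal, Taylor expansion in the point and the tangent plane gives
$$
\begin{aligned}
\Delta_\Sigma u&=-\mathcal Ru+O(e^2),\\
\operatorname{div}_\Sigma X&=\operatorname{div}_GX-\nabla X(\nabla u,\nabla u)+O\big(|X||u|e+|\nabla X||u|^2+\|X\|_{C^1}e^3\big),\\
\operatorname{Jac}(z|_\Sigma)&=1-\tfrac12|\nabla u|^2+O(|u|^2+e^3).
\end{aligned}\tag{3.1}
$$

Let $\tau\in(0,1/100)$ satisfy $\tau\ge a^\kappa$, where $\kappa$ is a small universal constant. We write $f\lesssim f'$ for $f\le C\tau^{-P}f'$, with $P$ universal, and we set $c=1/30$.

For the moment we assume that, for all necks $x\in B_{1-\tau/10}$,
$$\operatorname*{osc}_{\Sigma\cap B_s(x)}u\le\Lambda a\,(s/\tau)^{1/3}\qquad(\rho_x\le s\le\tau/20).\tag{3.2}$$
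Constants may depend on $\Lambda$. Proposition 4.3 will remove this assumption.

**Proposition 3.3.** *There is a minimal graph $S$ in $B_{1-\tau}$, the **centre**, with $\|S-G\|_{C^5}\lesssim a$. In Fermi coordinates over $S$, the following hold in $B_{1-\tau}$.*

1. *$\big|\int_\Sigma\varphi(z)\cdot u\big|\lesssim a^2\|\varphi\|_{C^1}$ for compactly supported $\varphi$.*
2. *Within $2a^{1/10}$ of a neck, $|u|\lesssim a^{1+c}$. At distance at least $a^{1/10}$ from the necks, $\Sigma$ consists locally of two graphs with $|\nabla u_i|\lesssim a^{9/10}$ and $|u_1+u_2|\lesssim a^{1+c}$.*
3. *$\int_{\{|u|\le b\}}|\nabla u|^2\lesssim ab$ for all $b>0$.*
4. *$\int_\Sigma|\nabla u|^3+\int_S|m-2|\lesssim a^{2+c}$, where $m(z)$ is the number of points of $\Sigma$ over $z$.*

*Proof.* We shrink the ball by $\tau/10$ several times.

(1) Multiplying the first line of (3.1) by $\chi^2u$, for a cut-off $\chi$, gives $\int|\nabla u|^2\lesssim a^2$. By the second line, $|\int_\Sigma\operatorname{div}_GX|\lesssim a^2\|X\|_{C^1}$. Solving the divergence equation yields a constant $\theta$ with
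$$\Big|\int_\Sigma\varphi-\theta\int_G\varphi\Big|\lesssim a^2\|\varphi\|_{C^1}.\tag{3.4}$$
Up to a small error, $\theta\in[3/2,2]$.

The first line also gives $|\int_\Sigma u\cdot L\psi|\lesssim a^2\|\psi\|_{C^2}$. Take $\psi=\chi L^{-1}\varphi$, with Dirichlet conditions and with $\chi=1$ near the support of $\varphi$. The commutator $[L,\chi]$ produces a Jacobi field $f$, all of whose derivatives are $\lesssim a$, such that
$$\Big|\int_\Sigma u\cdot\varphi-\int_Gf\cdot\varphi\Big|\lesssim a^2\|\varphi\|_{C^1}.$$
By the implicit function theorem there is a minimal graph $S$ whose distance from the graph of $f/\theta$ is $\lesssim a^2$. Now (3.4) gives (1).

(2) At a neck, interior estimates give $\rho_x^{-1}\le C\varepsilon+Ca/\min(\rho_x,\tau)^2$. Hence $\rho_x\le Ca$. Put $d=a^{1/10}$, and test (1) and (3.4) with bump functions of integral one and width $a^{1/5}$.

At distance at least $d$ from the necks, Lemma 2.4 (1) shows that $\Sigma$ is a union of graphs with gradient $\lesssim a/d$. By (3.4) there are two of them, and by (1), $|u_1+u_2|\lesssim a^{7/5}+a^{6/5}/d$. Near a neck, (1) and (3.2) give $|u|\lesssim ad^{1/3}$.

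(3) Multiply the first line of (3.1) by $\chi^2u\min\{1,b/|u|\}$.

(4) By (2) and (3), the energy within $2d$ of the necks is $\lesssim a^{2+c}$. This bounds $\int|\nabla u|^3$, and it remains to consider $m$ near the necks.

Fix a small $\varepsilon_1$. For a neck $x$, let $\sigma_x$ be the supremum of all $s\le d$ with $\operatorname{osc}_{B_s(x)}u\ge\varepsilon_1s$. By (3.2), $\sigma_x\lesssim a^{3/2}$. By Lemma 2.4 (2), $\sigma_x/\rho_x$ is large. Lemma 2.4 and compactness give
$$\int_{B_{2\sigma_x}(x)}|\nabla u|^2\ge C^{-1}\sigma_x^2,$$
since a conic or cone with only horizontal tangent planes would be a horizontal plane. By Vitali's lemma, the balls $B_{3\sigma_x}(x)$ cover an area $\lesssim a^{2+c}$, both on $\Sigma$ and after projection.

Let $z$ lie outside these projections, at distance $t\le d$ from the nearest projected neck $x$. By the choice of $\sigma_x$, the part of $\Sigma$ over the disc of radius $2t$ around $x$ lies in $B_{3t}(x)$. There $\Sigma$ is close to an almost horizontal cone of density two, and its curvature is at most $C/t$ near $z$. Thus $m(z)=2$. ∎

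The segment joining the two graphs in (2) is transverse to every sheet that approximates both. Therefore
$$w(0,r)\le\sup_{B_r}|u|\le Cw(0,r+\tau)+C\tau^{-P}a^{1+c}.\tag{3.5}$$

We now introduce the frequency. Let $\varrho$ be the distance on $S$ from a point. Let $\phi$ decrease smoothly from $1$ on $[0,1-\tau]$ to $0$ on $[1,\infty)$. With $\phi$ and $\phi'$ evaluated at $\varrho/r$, set
$$D=\int\phi|\nabla u|^2,\quad h=-\frac1r\int\frac{\phi'}{\varrho}|u|^2,\quad E=-\frac1r\int\phi'\,u\cdot\partial_\varrho u,\quad F=-\frac1r\int\phi'\varrho|\partial_\varrho u|^2 .$$
Then $E^2\le hF$. The **frequency** is $I=D/h$. For $r$ comparable to $1$, let $\mathcal E=C\tau^{-P}a^{2+c}$.

**Lemma 3.6.** *We have $\sup_{B_{(1-3\tau)r}}|u|^2\lesssim h(r)+\mathcal E$. Wherever $\mathcal E\le h$,*
$$r(\log h)'=2I+O(r^2+\mathcal E/h),\qquad r\big(\log(1+I)\big)'\ge-C(r^2+\mathcal E/h).$$

The term $r^2$ comes from the curvature of $g$ and of $S$, measured in the same unit of length as $r$.

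*Proof.* By (3.1), $\Delta_\Sigma|u|^2\ge-C|u|^2$. Testing with a radial function gives $\int\phi|u|^2\le Cr^2(h+\mathcal E)$. The mean value inequality then gives the first assertion.

Apply stationarity to a radial field multiplied by $|u|^2$, to $\phi u$, and to $\phi\varrho\partial_\varrho$. By (3.1) and Proposition 3.3 (4), the three results are
$$rh'=2E+O(r^2h+\mathcal E),\quad E=D+O(r^2h+\mathcal E),\quad rD'=2F+O\big(r^2(D+h)+\mathcal E\big).$$
For the last one, use $\int_S\operatorname{div}X=0$ and the bound on $m-2$. Since $F\ge E^2/h$,
$$rI'\ge\frac{2E(E-D)}{h^2}-C\Big(r^2+\frac{\mathcal E}h\Big)(1+I)\ge-C'\Big(r^2+\frac{\mathcal E}h\Big)(1+I).\qquad∎$$

## 4 Linear limits

**Proposition 4.1.** *Let $\Sigma_k$ be $a_k$-thin with $a_k\to0$, assume (3.2), and suppose that the metrics and the centres converge. Then $u/a_k$ converges locally uniformly to a continuous two-valued section $\pm v$.*

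*The section $v$ vanishes at accumulation points of necks. Away from these points the convergence is smooth and $Lv=0$. The energies converge, Lemma 3.6 holds for $v$ with $\mathcal E=0$, and*
$$C^{-1}\sup_{B_r}|v|\le\liminf\frac{w(0,r)}{a_k}\le\limsup\frac{w(0,r)}{a_k}\le\sup_{B_r}|v|.$$

*Proof.* At distance $t$ from the necks, (3.2) and Proposition 3.3 (2) give $|u|\le Ca_kt^{1/3}+o(a_k)$. Interior estimates give the convergence away from the necks. By Proposition 3.3 (3), no energy concentrates on $\{v=0\}$. Hence the identities above pass to the limit. The last assertion follows as in (3.5). ∎

We call $v$ a **linear limit**. By Lemma 3.6, on a connected domain $v$ either vanishes identically or has finite **order** $I(0+)$ at every point.

For an admissible sequence the limit geometry is flat. Then $v$ is a two-valued complex harmonic function off its zeros, and its frequency is monotone. The frequency is constant only if $v$ is homogeneous. The inner variation identity says that
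$$\Phi:=v_z\,\overline{v_{\bar z}}$$
is weakly holomorphic, and hence holomorphic.

**Lemma 4.2.** *Let $v\ne0$ be a linear limit of an admissible sequence, homogeneous of degree $\alpha>0$. Then $2\alpha$ is an integer. Its zeros other than $0$ form finitely many rays, across which $v$ vanishes to first order. If $\alpha=1/2$, then $v$ is a multiple of $z^{1/2}$ or of $\bar z^{1/2}$.*

*Proof.* If $v$ has no zero on the unit circle, then $2\alpha\in\mathbf N$ by Fourier expansion on the double cover.

Otherwise $v=br^\alpha\sin\alpha(\theta-\theta_0)$ on each sector where $v\ne0$, and each such sector has angle $\pi/\alpha$. So $\Phi$ is a non-zero entire function, homogeneous of degree $2\alpha-2$. Hence $2\alpha\in\{2,3,\dots\}$, and the sectors cover all but finitely many rays.

For $v=\beta z^{1/2}+\beta'\bar z^{1/2}$ we have $\Phi=\beta\bar\beta'/4z$. This forces $\beta\beta'=0$. ∎

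**Proposition 4.3.** *If $\varepsilon$ and $\delta$ are small, then (3.2) always holds, with a universal $\Lambda$.*

*Proof.* Let $K$ be the supremum of
$$\Big(\frac{1-|x|}{s}\Big)^{1/3}\operatorname*{osc}_{B_s(x)}u$$
over all necks $x$ and all $\rho_x\le s\le(1-|x|)/2$. Suppose that $K_k/a_k\to\infty$ along a sequence with $\varepsilon_k,\delta_k\to0$. Choose almost maximizing pairs $(x_k,s_k)$, with oscillation $b_k$. Then $s_k\ll1-|x_k|$.

Replace $G$ locally by a minimal graph through $x_k$ that differs from $G$ by $O(a_k)$ on the scale $1-|x_k|$. This changes oscillations at scale $s$ by $O(a_ks/(1-|x_k|))$, which is negligible. By maximality, $|u|\le Cb_kR^{1/3}$ on $B_{Rs_k}(x_k)$, and the corresponding Hölder bound holds at all nearby necks.

Suppose $b_k/s_k\not\to0$. The limit at $(x_k,s_k)$ is then a conic or a cone which lies within $O(R^{1/3})$ of a plane but not in that plane. This is impossible.

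So $b_k/s_k\to0$, and Proposition 4.1 applies on every ball. The rescaled $u/b_k$ converges to $f\pm v$, with $f$ harmonic and $|f|+|v|\le C|z|^{1/3}$. Thus $f=0$. If $v\neq0$, its frequency is constant and equal to $1/3$, contrary to Lemma 4.2. Hence $v=0$, although the limit has oscillation one on $B_1$. This is a contradiction. ∎

By a diagonal argument, blow-ups of linear limits are again linear limits. So are blow-downs, when the growth is polynomial. In particular, all orders are integer multiples of $1/2$.

The next result is the second place where stability enters.

**Proposition 4.4.** *Let $v$ be an entire linear limit of an admissible sequence. Suppose that $v=O(|z|^{5/4})$ and that $v$ has a zero of order $1/2$. Then $v^2$ or $\bar v^2$ is a polynomial in $z$ of degree at most two.*

*Proof.* The frequency at infinity is at most one. So $\int_{B_R}|\nabla v|^2\le CR^2$, and $\Phi$ is constant.

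A zero of order one would make $v$ homogeneous of degree one, and such a function has no zero of order $1/2$. So all zeros have order $1/2$. By Lemma 4.2 they are isolated branch points, with leading term $z^{1/2}$ (positive) or $\bar z^{1/2}$ (negative). After conjugating $v$, we may assume that there is a positive one.

*Stability passes to $v$.* Let $\xi$ be a compactly supported vector field. Let $Y$ be a two-valued function, odd like $v$, with compact support away from the zeros. We claim that the energy of
$$v_t=(v+tY)\circ(\mathrm{id}+t\xi)^{-1}$$
has non-negative second derivative at $t=0$.

Extend $Y$ to a function $\tilde Y(z,u)$ that vanishes near $u=0$. Deform $\Sigma_k$ by
$$(z,u)\mapsto\big(z+t\xi,\ u+ta_k\tilde Y(z,u/a_k)\big).$$
Away from the zeros the convergence is smooth. There the area equals twice the area of the projection, plus $a_k^2/2$ times the energy, plus $o(a_k^2)$.

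Near the zeros, the Jacobian of the deformation is that of $\mathrm{id}+t\xi$ on $S$, up to $O(e^2)$. By Proposition 3.3 (3) and (4), this region contributes twice the area of its projection, up to an arbitrarily small multiple of $a_k^2$.

These expansions hold with two derivatives in $t$, and the total projected area is constant. This proves the claim. By approximation in $W^{1,2}$, it also holds when $Y=O(|z-z_0|^{1/2})$ and $\nabla Y=O(|z-z_0|^{-1/2})$ at each zero $z_0$.

*The test field.* Put $p=v_z$ and $q=v_{\bar z}$, so that $\Phi=p\bar q$. Suppose that $\Phi\neq0$, and choose a unit complex number $\omega$ with $\omega^2\Phi<0$. Let $f$ be a real cut-off that is locally constant near the zeros. Let $\xi=\omega f$ near the positive zeros and $\xi=0$ near the negative ones. Set
$$Y=\xi p+\bar\xi q-\omega fp .$$

The integral of the Jacobian of $v_t$ does not depend on $t$. So it suffices to expand $\int|\bar\partial v_t|^2$.

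Small discs around the zeros contribute $o(1)$ to the coefficient of $t^2$. Indeed, $\bar\partial v_t$ is independent of $t$ near a negative zero. Near a positive zero it equals $(q+t\bar\xi q_{\bar z})(z-t\xi)$, and $q=O(|z-z_0|^{1/2})$.

Outside these discs,
$$v_t=v-t\omega fp+t^2v_2+O(t^3).$$
Here $v_2=\frac12(\xi^2p_z-\bar\xi^2q_{\bar z})$ near positive zeros and $v_2=0$ near negative ones. The function $\bar q$ is holomorphic, and $\oint\bar q\,p_z\,dz=\Phi\oint dp/p=-\pi i\Phi$ around a positive zero. By Stokes' theorem, the coefficient of $t^2$ is
$$\int|\bar\partial f|^2|p|^2+\frac\pi2\,\omega^2\Phi\sum_{z_0\ \rm positive}f(z_0)^2 .$$
A logarithmic cut-off, flattened on tiny discs around the zeros, makes this negative. Therefore $\Phi=0$.

The double cover is connected, so $q=0$ identically. Thus $v^2$ is entire, with at most quadratic growth. ∎

## 5 Counting necks

A **model** of an admissible sequence is its varifold limit if this is a conic or a non-flat cone. If the limit is a flat cone, a model is a non-zero linear limit. In the latter case, the model at $(y_k,s_k)$ is normalized by $w(y_k,s_k)$. It is entire provided $w(y_k,Rs_k)\le C_R\,w(y_k,s_k)$ for all $R$.

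The **singular points** of a model are its vertices, to which we assign order one, or its zeros. Necks whose scale tends to zero accumulate only at singular points.

A homogeneous model of degree one is **conformal** if it is a pair of complex lines for some orthogonal complex structure, or if it equals $\pm\beta z$ or $\pm\beta\bar z$. It is **degenerate** if it is singular along a line.

**Lemma 5.1.** *Let $\beta>0$ with $2\beta\notin\mathbf Z$, and put $f_\beta(s)=s^{-\beta}w(x,s)$. There are $C$ and $\delta$ such that, for every neck $x\in B_1$ of a $\delta$-admissible surface,*
$$f_\beta(s')\le C\max\{f_\beta(s),f_\beta(s'')\}\qquad(R_0\rho_x\le s\le s'\le s''\le1).$$

*Proof.* Take a sequence of counterexamples in which $s'$ almost maximizes $f_\beta$ on $[s,s'']$. Since $w$ is monotone, $s'\ll s''$. Since $w(x,R_0\rho_x)\ge\rho_x/R_0$, also $\rho_x\ll s'$. Consider the model at $(x,s')$.

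It is not a cone, because the width of a cone is comparable to the radius and $\beta\ne1$. So it is an entire $v\ne0$.

If $s/s'\not\to0$, then $v$ vanishes on a disc, which is impossible. Otherwise $|v|\le C|z|^\beta$ everywhere, so $v$ is homogeneous of degree $\beta$. This contradicts Lemma 4.2. ∎

Let $o$ be a singular point of order $\alpha$ of a model, and fix a small $s_0$. For a neck $y$ near $o$, choose $t(y)\in[R_0\rho_y,s_0]$ at which $f_{\alpha-1/4}$ is at most twice its infimum over this interval.

**Lemma 5.2.** *Let $y_k\to o$ be necks, and put $t_k=t(y_k)$. Then $t_k\to0$, and the following hold.*

1. *If $t_k\ll s_k\ll1$, the model at $(y_k,s_k)$ is homogeneous of degree $\alpha$.*
2. *The width of the model at $(y_k,t_k)$ grows at a rate between $R^{\alpha-1/4}$ and $R^{\alpha+1/4}$. This model is a conic, or a cone (only if $\alpha>1$), or an entire $v$ of order less than $\alpha$ at $0$.*

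*Proof.* The width of the given model at $o$ behaves like $s^{\alpha+o(1)}$. Hence $t_k\to0$. Moreover, $f_{\alpha+1/4}(s_0)$ is much larger than $f_{\alpha+1/4}(s_1)$ for a fixed $s_1>s_0$.

Applied to $s'\le s_0\le s_1$, Lemma 5.1 shows that $f_{\alpha+1/4}(s')$ is also much larger than $f_{\alpha+1/4}(s_1)$. Applied to $s\le s'\le s_1$, it then gives the upper bound in
$$C^{-1}(s'/s)^{\alpha-1/4}\le\frac{w(y_k,s')}{w(y_k,s)}\le C(s'/s)^{\alpha+1/4}\qquad(t_k\le s\le s'\le s_0).$$
The lower bound is Lemma 5.1 for the scales $t_k\le s\le s'$.

In case (1), the order at $0$ is therefore at least $\alpha-1/4$, and the frequency at infinity is at most $\alpha+1/4$. Both are multiples of $1/2$, so both equal $\alpha$. A cone can occur here only if $\alpha=1$.

In case (2), the choice of $t_k$ gives $w(y_k,Rt_k)\ge\frac12R^{\alpha-1/4}w(y_k,t_k)$ whenever $R_0\rho_{y_k}/t_k\le R\le1$. This proves the remaining assertions. ∎

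**Proposition 5.3.** *Necks do not accumulate at a singular point of a degenerate model.*

*Proof.* Suppose that necks $y_k$ converge to such a point, and apply Lemma 5.2 with $\alpha=1$. The model at $(y_k,t_k)$ is a hyperbola or, by Proposition 4.4, the square root of a quadratic polynomial or its conjugate. So the model at $(y_k,s_k)$ is conformal if $s_k/t_k\to\infty$ slowly.

Choose $\varepsilon_k\to0$ so slowly that $s_k\ll\varepsilon_k$ and the model at $(y_k,\varepsilon_k)$ is still degenerate. Let $s_k'\le\varepsilon_k$ be maximal such that $s_k\le|x-y_k|<s_k'$ contains no neck. Then $s_k\ll s_k'$.

We show that the model at $(y_k,s_k')$ is conformal. It then has no singular point other than $0$. This forces $s'_k=\varepsilon_k$, which is a contradiction.

Translate $y_k$ to $0$. By Lemma 2.4, in $2s_k\le|x|\le s_k'/2$ the surface consists of two annuli, on which $|A||x|\to0$ uniformly.

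For a map $f$ on a planar annulus, let $m_j(f)$ be the $L^2$-norm of $\nabla^2f$ on $\mathbb A_j=\{2^j\le|z|\le2^{j+1}\}$. Let $\ell_j(f)$ be the mean of $\nabla f$ there. Then $|\ell_{j+1}-\ell_j|\le C(m_j+m_{j+1})$, and
$$m_j\le\tfrac18(m_{j-3}+m_{j+3})+C\sum_{|i-j|\le3}\|\Delta f\|_{L^2(\mathbb A_i)}.\tag{5.4}$$
For harmonic $f$, this holds because the Laurent series of $f_{zz}$ has no term $z^{-1}$. In general, subtract a Newtonian potential.

Write each annulus as a graph $u_i$ over its limiting plane at scale $s_k$. As long as the slope is small, the minimal surface system gives
$$|\Delta u_i|\le C(|\nabla u_i|+\delta_k)|\nabla^2u_i|+C\delta_k .$$
Summing (5.4) gives $\sum_jm_j(u_i)\to0$. So the slope tends to zero on the whole annulus. If the two limiting planes are distinct, this proves the claim.

If they coincide, set $f=u_1-u_2$. By Lemma 5.2 (1), at every scale $f$ converges smoothly, after normalization, to a non-zero linear map. Hence $m_j(f)/|\ell_j|\to0$ and $|\ell_{j+1}|/|\ell_j|\to1$, uniformly in $j$. Subtracting the two equations gives
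$$\|\Delta f\|_{L^2(\mathbb A_j)}\le o(1)\,m_j(f)+C\big(m_j(u_2)+\delta_k2^j\big)|\ell_j| .$$
Divide (5.4) by $|\ell_j|$ and sum. This gives $\sum_jm_j(f)/|\ell_j|\to0$. Thus $\ell_j/|\ell_j|$ is constant up to $o(1)$, and the model at $(y_k,s_k')$ is conformal. ∎

**Proposition 5.5.** *If an admissible sequence has a model, then every point in the domain of the model has a neighbourhood $U$ with $\limsup\int_{\Sigma_k\cap U}|A|^2<\infty$.*

*Proof.* By Lemma 2.4 (1), we need only consider a singular point $o$ at which necks $y_k$ accumulate. We argue by induction on $2\alpha$, where $\alpha$ is the order of $o$.

There are $R$ and $r$ such that, for large $k$, the annulus $Rt_k\le|x-y_k|\le r$ contains no neck. Otherwise Lemma 5.2 (1) would give a homogeneous model with necks accumulating at a singular point other than $0$. By Lemmas 2.2 and 4.2, the blow-up at that point is degenerate. This contradicts Proposition 5.3.

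In particular, all necks near $o$ converge to $o$. We may therefore choose $y_k$ so that $t(y_k)$ is at most twice the infimum of $t$ over these necks.

Increase $R$ and decrease $r$. By Lemma 2.4, $\Sigma_k$ is then smoothly close to a cone at every scale of the annulus. So it consists there of at most two annuli, whose boundaries have bounded total geodesic curvature. By the Gauss equation and the Gauss–Bonnet theorem, their total curvature is bounded.

It remains to treat $B_{Rt_k}(y_k)$, using Lemma 5.2 (2). For a conic there is nothing to prove. For a cone, the induction hypothesis applies.

For an entire $v$, the induction hypothesis applies unless necks $y_k'$ accumulate at a zero of order $\alpha$. In that case $v$ is homogeneous about this zero. For small $\eta$, the value of $f_{\alpha-1/4}$ at $y_k'$ and scale $\eta t_k$ is then at most $C\eta^{1/4}$ times its infimum over $[t_k/4,s_0]$. Hence $t(y_k')<t_k/4$, contrary to the choice of $y_k$. ∎

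## 6 Unique continuation

To apply Proposition 5.5 we need a non-zero model. Here we show that one exists unless the two sheets coincide. The difficulty is that the centre changes from scale to scale, while the frequency may be very large.

**Proposition 6.1.** *Let $V$ be as in Theorem 1.3, and let $0$ be a point of density two in a chart. Let $w(r)$ be the width of $\operatorname{spt}V$ in $B_r$. If $w(r)>0$ for all $r>0$, then $\limsup_{r\to0}w(r/2)/w(r)>0$.*

*Proof.* Otherwise $w$ vanishes to infinite order. We derive a polynomial lower bound, which is a contradiction. Fix $\gamma>0$ much smaller than $c$. After rescaling, $w(r)\le\varepsilon r^{12}$ for $r\le2$, with $\varepsilon$ and $\delta$ as small as we wish. Section 3 applies to $V$ by passing to the limit from $\Sigma_k$.

*The starting scale.* Put $\tau_n=2^{-n}/1000$, $\bar r_0=1$ and $\bar r_{n+1}=(1-50\tau_n)\bar r_n$. Since $\bar r_n>1/2$ and $w(1/2)>0$, there is a first $n$ with
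$$w(\bar r_{n+1})\ge w(\bar r_n)^{1+\gamma}.$$
For $i\le n$ we have $w(\bar r_i)\le\varepsilon^{(1+\gamma)^i}$. Set $a=w(\bar r_n)$ and $\tau=\tau_n$. Then $a$ is smaller than any prescribed power of $\tau$.

Choose sheets that almost realize the widths $w(\bar r_i)$. By the constancy theorem, $V$ leaves no hole in such a sheet that is much larger than the width. So consecutive sheets differ in the interior by at most $C\tau_i^{-P}w(\bar r_i)$ in $C^5$. These differences have a small sum. Hence the last sheet has small $C^5$-norm on $B_{r_0}$, where $r_0=(1-\tau)\bar r_n$.

*The iteration.* Put $r_j=(1-10\tau)^jr_0$. Let $S_0$ be the centre in $B_{r_0}$ over the last sheet, and put $a_0=3a$. Given $S_j$, let $a_{j+1}$ be the supremum of $|u|$ on $B_{r_{j+1}}$, and let $S_{j+1}$ be the centre in that ball over $S_j$.

We follow the quantities $h_j$, $D_j$ and $I_j$ of $S_j$, centred at the foot of $0$, on the overlapping intervals
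$$J_j=[(1-20\tau)r_j,\ (1-2\tau)r_j].$$
The error in Lemma 3.6 is $\mathcal E_j\lesssim(a_j/r_j)^ca_j^2$.

By Proposition 3.3 (1), (3.4) and interior estimates, the distance between $S_j$ and $S_{j+1}$ is quadratic in the amplitude, up to a power of $\tau$. So passing from one centre to the next changes $h$ and $D$ by $\lesssim\mathcal E_j$.

On $J_0$, Lemma 3.6 and (3.5) give $a^{2+2\gamma}\lesssim h_0\lesssim a^2$. By the mean value theorem, there is a radius in $[(1-4\tau)r_0,(1-2\tau)r_0]$ at which
$$1+I_0\le N:=C\tau^{-1}\big(\gamma\log(1/a)+\log(1/\tau)\big).$$

We claim that $1+I\le C_1N$ at all smaller radii, for a universal $C_1$. Suppose this holds down to some radius. Then $h$ varies on each $J_j$ by a factor of at most $e^{C\tau N}$. Lemma 3.6 gives $a_{j+1}^2\lesssim h_j((1-5\tau)r_j)$, and $h_j\lesssim a_{j+1}^2$ at radii below $(1-\tau)r_{j+1}$. Hence, with $\Lambda'=a^{-C\gamma}\tau^{-C}$,
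$$a_j^2\le\Lambda'h_j\ \text{ on }J_j,\qquad a_j\le\Lambda'a_{j+1}.$$

The last term in (3.5) can therefore be absorbed, and
$$a_{j+1}\le Cw(r_j)\le C\min\{a,r_j^{12}\}\le Ca^{1/2}r_j^6 .$$
It follows that the centres keep a small $C^5$-norm. It also follows that
$$\sum_j\sup_{J_j}\frac{\mathcal E_j}{h_j}\lesssim\Lambda'a^{c/2}.$$
The right-hand side is smaller than any prescribed power of $\tau$, because $\gamma$ is much smaller than $c$. By Lemma 3.6, $\log(1+I)$ has increased by at most a universal constant. The claim follows by continuity.

Integrating the equation for $\log h$ gives $h(r)\ge C^{-1}a^3r^{CN}$. Since $h_j\lesssim a_{j+1}^2\le Cw(r_j)^2$ near the lower end of $J_j$, the width has a polynomial lower bound. ∎

## 7 Proof of Theorem 1.3

Call $x\in M$ **good** if $\limsup\int_{\Sigma_k\cap U}|A|^2<\infty$ for some neighbourhood $U$ of $x$.

Near a good point, $\Sigma_k$ converges smoothly away from finitely many points [An]. The limit has finite area and finite total curvature. Its punctures are removable [SU], so $V$ is a finite sum of branched minimal discs there. By Lemma 2.2, points of density less than two are good.

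**Densities between two and three do not occur.** Let $W$ be a tangent cone of density less than three. Its link is a finite geodesic net [AA]. At a point other than $0$, the tangent cone of $W$ is a union of half-planes. Their number is even, because $W$ is a limit of surfaces without boundary [Wh]. So it is at most four, and this tangent cone is the limit of an admissible sequence.

If it consists of four half-planes and is not flat, then the convergence is smooth by Proposition 5.3. So it is a pair of planes. Thus the link is a union of great circles, and the density of $W$ is an integer.

**Points of density two.** Suppose that $x$ has density two and is not good. Given radii $r_j\to0$, we can choose arbitrarily large $k_j$ such that $\Sigma_{k_j}$ has total curvature at least $j$ in $B_{r_j/j}(x)$. The rescalings of $\Sigma_{k_j}$ by $r_j^{-1}$ form an admissible sequence. By Proposition 5.5, this sequence has no model.

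Hence every tangent cone at $x$ is flat. If the width of $V$ were positive at all radii, Proposition 6.1 would provide radii $r_j$ with a non-zero linear limit. So the width vanishes in some ball. Near $x$, therefore, $V$ is a smooth minimal surface with multiplicity two. This proves (1).

**The global bound.** Assume that $M$ is closed and that the density is less than three everywhere. By (1) and unique continuation for branched minimal surfaces, a point $x$ that is not good lies on a closed, connected, embedded minimal surface $S$, near which $V$ is $S$ with multiplicity two.

Fix a small $r$. Let $a_k\to0$ be the supremum, over $y\in S$, of the width of $\Sigma_k$ in $B_r(y)$. If $a_k=0$, then $\Sigma_k$ has bounded curvature near $S$. So assume that $a_k>0$.

Apply Proposition 4.1 in each of these balls. Each local limit is half the difference of the two sheets, divided by $a_k$. So the local limits fit together to a two-valued section $\pm v$ of the normal bundle of $S$.

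This section is not zero. If it were, every local centre would lie within $o(a_k)$ of $\Sigma_k$, and neighbouring centres would agree up to $o(a_k)$ in $C^5$. Glue them with a partition of unity over $B_{2r}(y)$, and correct the result by the implicit function theorem. This would give a sheet within $o(a_k)$ of $\Sigma_k\cap B_r(y)$ for every $y$, contrary to the definition of $a_k$.

Since $S$ is connected, $v$ has finite order at $x$. A blow-up of $v$ at $x$ is then a non-zero model for a diagonal sequence chosen as in the previous step. This contradicts Proposition 5.5.

Thus every point is good, and the total curvature of $\Sigma_k$ is bounded. The number of components is bounded by monotonicity. The Gauss equation and the Gauss–Bonnet theorem now bound the genus. ∎
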